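\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{H^{N-1}}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ques}[theo]{Question}

\title{Local finiteness for Mumford-Shah minimizers in every dimension, and the critical dimension for quasiminimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} Let $(u,K)$ minimize the Mumford-Shah functional in $\Omega\subset\R^N$. We prove a Hardy-Sobolev inequality on $\Omega\setminus K$, valid for every $N$. It implies that $\Omega\setminus K$ has locally finitely many connected components. We also find exactly when such finiteness follows from quasiminimality alone. For $N\le4$, a quasiminimal set cuts out a uniformly bounded number of components at every scale. For each $N\ge5$, we construct one with infinitely many components accumulating at interior points.

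\section*{Introduction}

An image on a bounded open set $\Omega\subset\R^N$, $N\ge2$, is a function $g\in L^\infty(\Omega)$. To cut it into regions, D. Mumford and J. Shah \cite{ms} minimize
$$J(u,K):=\int_{\Omega\setminus K}|\nabla u|^2dx+\int_\Omega(u-g)^2dx+\HH(K)$$
among relatively closed sets $K$ and functions $u\in W^{1,2}_{loc}(\Omega\setminus K)$. The regions are the connected components of $\Omega\setminus K$. Minimizers exist by \cite{dcl}. We always take them reduced, that is, $u$ has no $W^{1,2}_{loc}$ extension to the complement of a smaller closed set.

In the plane, the conjecture that $K$ is locally a finite union of $C^1$ arcs has recently been proved \cite{dea,oai}. In higher dimension, $K$ is a $C^1$ hypersurface almost everywhere \cite{afp1}, and even outside a set of dimension less than $N-1$ (see \cite{d,dpf}). In $\R^3$, A. Lemenant \cite{lem} described $K$ wherever it is close to one of the three minimal cones. These results give no information on the number of regions near the remaining points. The following question goes back to G. David \cite[p.~368]{d}.

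\begin{ques}\label{q}
Do only finitely many components of $B(x,2r)\setminus K$ meet $B(x,r)$? Is their number bounded independently of $x$ and of the small radius $r$?
\end{ques}

Both answers are positive for $N=2$. C. Labourie and A. Lemenant \cite{ll} record local finiteness as unknown for $N\ge3$. They identify it as the first obstacle to the existence of escaping paths, and to the conjecture of E. De Giorgi \cite{dg} that $u$ has at most $N+1$ limit values at each point. For the piecewise constant model, local finiteness is due to G. Congedo, U. Massari and I. Tamanini \cite{ct,mt}. There the blow-up limits are area-minimizing cones, which is not the case in general for $J$.

Our first result holds in every dimension. Set $G:=\max(1,\|g\|_\infty)$ and $d(y):=\mathrm{dist}(y,K)$.

\begin{theo}\label{hardy}
There is a constant $C=C(N)$ with the following property. Let $(u,K)$ be a reduced minimizer of $J$, let $r\le C^{-1}G^{-6}$ and $B(x,100r)\subset\Omega$. Then every $f\in W^{1,1}(\Omega\setminus K)$ that vanishes outside $B(x,r)$ satisfies
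$$\int_\Omega\frac{|f|}{\sqrt d}+\|f\|_{L^{\frac{2N}{2N-1}}}\le CG\int_{\Omega\setminus K}|\nabla f|.$$
\end{theo}

The function $f$ may jump freely across $K$. The first half of Question \ref{q} follows.

\begin{cor}\label{finite}
Let $(u,K)$ be a reduced minimizer of $J$.

i) For $x$ and $r$ as in Theorem \ref{hardy}, at most $C(G^2/r)^N$ components of $B(x,r)\setminus K$ meet $B(x,r/2)$.

ii) If $\Omega$ is a rectangular box, the number of components of $\Omega\setminus K$ is finite, with a bound depending only on $\Omega$ and $G$.

iii) The embedding of $W^{1,2}(\Omega\setminus K)$ in $L^2_{loc}(\Omega)$ is compact.
\end{cor}

The second half of the question is invariant under blow-up, and in a blow-up the jumps of $u$ may become infinite. The competitors then have to keep the regions apart, and even a locally constant $u$ is of interest. Since no monotonicity formula is known for $J$ when $N\ge3$, one would like an argument that uses the surface energy only up to multiplicative constants. This leads to the following definitions.

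\begin{defin}
Let $K$ be relatively closed in an open set $\Omega\subset\R^N$, and let $B$ be a ball with $\bar B\subset\Omega$. A competitor for $K$ in $B$ is a relatively closed set $L$ such that $L\setminus B=K\setminus B$, and such that points of $\Omega\setminus(B\cup K)$ lying in different components of $\Omega\setminus K$ also lie in different components of $\Omega\setminus L$.
\end{defin}

\begin{defin}
Let $M\ge1$. A relatively closed set $K\subset\Omega$ of locally finite $\HH$ measure is $M$-quasiminimal if every competitor $L$, in any ball, satisfies
$$\HH(K\setminus L)\le M\,\HH(L\setminus K).$$
\end{defin}

This class contains the sets that minimize any surface energy comparable to area. G. David and S. Semmes \cite{ds} proved the John property for quasiminimal surfaces that bound two regions. With no restriction on the number of regions, C. Labourie and Y. Teplitskaya \cite{lt} proved local finiteness and the local John property for $N=2$ and $N=3$. We settle local finiteness in all the other dimensions.

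\begin{theo}\label{low}
Let $N\le4$, let $K$ be $M$-quasiminimal in $\Omega\subset\R^N$, and let $B(x,2r)\subset\Omega$. Then at most $C(M)$ components of $B(x,2r)\setminus K$ meet $B(x,r)$.
\end{theo}

\begin{theo}\label{high}
For each $N\ge5$ there are $M\ge1$, an $M$-quasiminimal set $K\subset\R^N$ and a nonempty closed set $S\subset K$ such that every ball centered on $S$ meets infinitely many components of $\R^N\setminus K$. The set $K$ is the support of the restriction of $\HH$ to $K$.
\end{theo}

Here is the corresponding statement for pairs $(u,K)$. Global minimality is meant as in \cite{lem}: one compares with all $(v,L)$ such that $L$ is a competitor for $K$ in a ball and $v=u$ outside that ball.

\begin{cor}\label{weight}
For each $N\ge5$ there is a lower semicontinuous weight $\sigma:\R^N\to\{1,M\}$ and a global minimizer $(u,K)$ of $\int|\nabla u|^2+\int_K\sigma\,d\HH$ such that $0\le u\le1$ and every number in $[0,1]$ is a limit value of $u$ at the origin.
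\end{cor}

We do not prove a bound independent of $r$ for minimizers of $J$ itself. Theorem \ref{high} shows that, from dimension $5$ on, no such bound can come from the quasiminimality of the blow-up limits alone. Theorem \ref{low} concerns sets, with no Dirichlet energy. We also leave untouched the conjecture that the singular part of $K$ has dimension at most $N-2$.

Let us describe the proofs. It is classical that one can erase a piece of $K$ across which the jump of $u$ is small, and that one can create such a piece by changing a constant in a region (see \cite{d}). For Theorem \ref{hardy} we replace $u$ by a constant on an arbitrary set and average over this constant. A piece of boundary of size $\rho$ is then erased with probability about $\sqrt\rho/G$. For a thin region this beats the cost of cutting it, which is only a fraction of order $\rho$ of its area per unit length.

For Theorem \ref{low} we merge small regions, as in \cite{ct,mt}. The new point is an iteration on the decay exponent of their total volume. Each step improves this exponent by at least $2/\sqrt{N-1}-1$, which is positive exactly when $N\le4$.

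In Theorem \ref{high} the regions are trees of thin tubes. Along a long tube the neighboring region keeps changing, so that no merging is profitable. These neighbors are thin trees as well. Quasiminimality is checked with a family of paths, which plays the role of the paired calibrations of \cite{lm}.

Sections 1, 2 and 3 contain the proofs of Theorems \ref{hardy}, \ref{low} and \ref{high}, and can be read independently. We write $\partial^*E$ for the reduced boundary of $E$ and $P(E;A)$ for its perimeter in $A$. Standard facts on $BV$ functions and Caccioppoli partitions are taken from \cite[Chapters 3 and 4]{afp}.

\section{Construction of a competitor}

In this section $(u,K)$, $x$ and $r$ are as in Theorem \ref{hardy}, and constants depend only on $N$.

\subsection{Choice of the scale}

We use the following facts from \cite{dcl} and \cite[Chapter 7]{afp}. We have $|u|\le G$, $u\in SBV(\Omega)$, $K=\Omega\cap\overline{S_u}$ and $\HH(K\setminus S_u)=0$, where $S_u$ is the jump set. The function $u$ minimizes
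\begin{equation}\label{weak}
\int_\Omega|\nabla v|^2+\int_\Omega(v-g)^2+\HH(S_v)
\end{equation}
on $SBV(\Omega)$. Conversely, any minimizer of \eqref{weak}, with the closure of its jump set, is a reduced minimizer of $J$. If $B(y,\rho)\subset\Omega$ and $\rho\le C^{-1}G^{-2}$, then
\begin{equation}\label{upper}
\int_{B(y,\rho)}|\nabla u|^2+\HH(K\cap B(y,\rho))\le C\rho^{N-1},
\end{equation}
and $\HH(K\cap B(y,\rho))\ge C^{-1}\rho^{N-1}$ if moreover $y\in K$. By a covering argument, for $y\in B(x,r)$ and $0<s\le\rho\le20r$,
\begin{equation}\label{tube}
|B(y,\rho)\cap\{d<s\}|\le Cs\rho^{N-1},\qquad\text{hence}\qquad\int_{B(y,\rho)}d^{-1/2}\le C\rho^{N-\frac12}.
\end{equation}

\begin{lem}\label{scale}
Let $0<\varepsilon<1/2$, $y\in B(x,r)$ and $\rho\le2r$. There is $s\in[c(\varepsilon)\rho,\rho]$, with $c(\varepsilon)>0$, such that $O:=B(y,2\rho)\cap\{d<s\}$ satisfies
$$\int_O|\nabla u|\le C\varepsilon\sqrt s\,\rho^{N-1}.$$
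\end{lem}

{\bf Proof :} The layers $B(y,2\rho)\cap\{\varepsilon^2s\le d<s\}$, for $s=\varepsilon^{2j}\rho$ and $0\le j<\varepsilon^{-2}$, are disjoint. By \eqref{upper}, one of them carries a Dirichlet energy at most $C\varepsilon^2\rho^{N-1}$. Its volume is at most $Cs\rho^{N-1}$. The rest of $O$ has volume at most $C\varepsilon^2s\rho^{N-1}$ and energy at most $C\rho^{N-1}$. Apply the Cauchy-Schwarz inequality on both parts. \qed

\subsection{Opening holes}

\begin{prop}\label{holes}
Let $E\subset B(x,r)$ have finite perimeter. Let $B_i=B(y_i,\rho_i)$ be balls centered in $B(x,r)$, such that the $2B_i$ are disjoint and $|E\cap B_i|=\frac12|B_i|$. Then
$$\sum_i\rho_i^{N-\frac12}\le CG\big(\HH(\partial^*E\setminus K)+G^2|E|\big).$$
\end{prop}

{\bf Proof :} We may assume that the family is finite. Note that $\rho_i\le2r$. By the relative isoperimetric inequality, $\HH(\partial^*E\cap B_i)\ge2c_1\rho_i^{N-1}$. The balls in which at least half of this measure lies outside $K$ contribute at most $C\sqrt r\,\HH(\partial^*E\setminus K)$ to the sum. So we may assume that
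\begin{equation}\label{inK}
\HH(\partial^*E\cap K\cap B_i)\ge c_1\rho_i^{N-1}\quad\text{for all }i.
\end{equation}

Let $\varepsilon$ be a small constant. Take $s_i$ and $O_i$ from Lemma \ref{scale} and set $\tau_i:=\sqrt{\varepsilon s_i}$. Choose a Lipschitz function $0\le\eta_i\le1$ with compact support in $O_i$, equal to $1$ on $B_i\cap\{d<s_i/2\}$, with $|\nabla\eta_i|\le C/s_i$. For $c\in[-2G,2G]$, set $A_i:=\{|u-c|<\tau_i\}$ and
$$v:=c\ \text{ on }E,\qquad v:=u+\sum_i\eta_i\,(c-u){\bf 1}_{A_i}\ \text{ on }\Omega\setminus E.$$
For almost every $c$ the $A_i$ have finite perimeter, and $v\in SBV(\Omega)$. Up to a null set, $S_v\setminus K$ is contained in the union of $\partial^*E$ and the sets $O_i\cap\partial^*A_i$.

Let $u^e$ be the trace of $u$ on $\partial^*E$ from the outside of $E$, and let
$$R_i(c):=\{y\in\partial^*E\cap K\cap B_i\,;\ |u^e(y)-c|<\tau_i\}.$$
At a point of $R_i(c)$, the set $E\cup A_i$ has density $1$, and $\eta_i=1$ nearby. Thus $v$ has approximate limit $c$ there, and $R_i(c)$ is disjoint from $S_v$.

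On $E$ we have $\nabla v=0$ and $(v-g)^2\le9G^2$. On $O_i\cap A_i\setminus E$ we have $|v-u|\le\tau_i$ and $|\nabla v|\le|\nabla u|+C\tau_i/s_i$. Elsewhere $v=u$. Since $u$ minimizes \eqref{weak},
\begin{equation}\label{compare}
\sum_i\HH(R_i(c))\le\HH(\partial^*E\setminus K)+9G^2|E|+\sum_ie_i(c),
\end{equation}
where
$$e_i(c):=\HH(O_i\cap\partial^*A_i\setminus K)+C\int_{O_i\cap A_i}\Big(\frac{\tau_i}{s_i}|\nabla u|+\frac{\tau_i^2}{s_i^2}+G\tau_i\Big).$$

We integrate \eqref{compare} over $c\in[-2G,2G]$. Since $|u^e|\le G$ and $\tau_i\le G$, \eqref{inK} gives
$$\int\HH(R_i(c))\,dc\ge2c_1\sqrt\varepsilon\,\sqrt{s_i}\,\rho_i^{N-1}.$$
A given point belongs to $A_i$ for a set of values of $c$ of length at most $2\tau_i$. By the coarea formula in $O_i\setminus K$, Lemma \ref{scale}, \eqref{tube} and the inequality $Gs_i^{3/2}\le1$,
$$\int e_i(c)\,dc\le(2+C\varepsilon)\int_{O_i}|\nabla u|+C\Big(\frac{\tau_i^3}{s_i^2}+G\tau_i^2\Big)|O_i|\le C\varepsilon\sqrt{s_i}\,\rho_i^{N-1}.$$
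Fix $\varepsilon$ so that $C\varepsilon\le c_1\sqrt\varepsilon$. The terms $e_i$ are then absorbed by the left-hand side, and we conclude because $s_i\ge c(\varepsilon)\rho_i$. \qed

\subsection{Conclusion about finiteness}

{\bf Proof of Theorem \ref{hardy} :} Let $E\subset B(x,r)$ have finite perimeter. Every density point of $E$ in $B(x,r)$ is the center of a ball in which $E$ has exactly half of the volume. Its radius is at most $\min(2r,C|E|^{1/N})$. By the Vitali lemma we select such balls $B_i$ so that the $2B_i$ are disjoint and the $10B_i$ cover almost all of $E$.

The sum $\Sigma:=\sum\rho_i^{N-1/2}$ is finite by Proposition \ref{holes}. The covering and \eqref{tube} give
$$|E|\le C\sqrt r\,\Sigma,\qquad|E|^{1-\frac1{2N}}\le C\Sigma,\qquad\int_Ed^{-1/2}\le C\Sigma.$$
As $G^3\sqrt r$ is small, the first inequality allows us to absorb the term $G^3|E|$ in Proposition \ref{holes}. Hence
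\begin{equation}\label{iso}
\int_Ed^{-1/2}+|E|^{1-\frac1{2N}}\le CG\,\HH(\partial^*E\setminus K).
\end{equation}

To prove the theorem we may assume that $f$ is nonnegative and bounded. Then $f\in BV(\Omega)$, because $K$ is closed and of finite measure. Apply \eqref{iso} to the sets $\{f>t\}$ and integrate in $t$. The coarea formula in $\Omega\setminus K$ and the Minkowski inequality give the result. \qed

\medskip
{\bf Proof of Corollary \ref{finite} :} i) Let $U$ be a component of $B(x,r)\setminus K$ that meets $B(x,r/2)$, and let $V(t):=|U\cap B(x,t)|$. Applying \eqref{iso} to $U\cap B(x,t)$, we get $V^{1-1/(2N)}\le CGV'$ almost everywhere on $(0,r)$. Since $V>0$ on $[r/2,r]$, we obtain $|U|\ge C^{-1}(r/G)^{2N}$. The bound follows by comparing volumes.

ii) Extend $u$ and $g$ by even reflections to the box $\tilde\Omega$ made of $3^N$ copies of $\Omega$. The extension of $u$ has no jump on the mirror faces, and it minimizes \eqref{weak} in each copy. So it minimizes \eqref{weak} in $\tilde\Omega$. Let $\tilde K$ be the closure of its jump set, so that $\tilde K\cap\Omega=K$. A path in $\tilde\Omega\setminus\tilde K$ between two points of $\Omega$ can be folded into $\bar\Omega\setminus\tilde K$, and then pushed slightly into $\Omega\setminus K$. It is therefore enough to cover $\bar\Omega$ by finitely many small balls and to apply i) in $\tilde\Omega$.

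iii) Let $\varphi\in C_c^\infty(B(x,r))$ be nonnegative. Theorem \ref{hardy}, applied to $\varphi f^2$, bounds $\int\varphi f^2d^{-1/2}$ by a multiple of $\|f\|_{W^{1,2}(\Omega\setminus K)}^2$. So a bounded sequence has uniformly small $L^2$ norm near $K$, locally in $\Omega$. Away from $K$ we use the Rellich theorem. \qed

\section{Quasiminimal sets in low dimension}

Here $K$ is $M$-quasiminimal, and constants may depend on $N$ and $M$. We normalize $B(x,2r)=B(0,2)$. Comparison with $(K\setminus B)\cup\partial B$ shows that
\begin{equation}\label{area}
\HH(K\cap B)\le C\rho^{N-1}
\end{equation}
for every ball $B$ of radius $\rho$ with $\bar B\subset\Omega$.

Let $E_i$ be the components of $B(0,2)\setminus K$, and set $\Gamma_{ij}:=\partial^*E_i\cap\partial^*E_j$ for $i\ne j$. The $E_i$ form a Caccioppoli partition. For $B\subset B(0,2)$ we have $P(E_i;B)=\sum_{j\ne i}\HH(\Gamma_{ij}\cap B)$ and $\sum_iP(E_i;B)\le2\HH(K\cap B)$.

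\subsection{Merging components}

\begin{lem}\label{merge}
Let $I$ be a set of indices and $k$ an index. Let $U:=\bigcup_{i\in I}E_i$, and let $\Gamma$ be the union of the $\Gamma_{ij}$ with $i,j\in I\cup\{k\}$. If $\bar B\subset B(0,2)$, then
$$\HH(\Gamma\cap B)\le M\,\HH(U\cap\partial B).$$
In particular, if $B(y,t+h)\subset B(0,2)$,
\begin{equation}\label{merge2}
\HH(\Gamma\cap B(y,t))\le\frac Mh\,|U\cap B(y,t+h)|.
\end{equation}
\end{lem}

{\bf Proof :} The open set $W:=U\cup E_k$ has density $1$ at the points of $\Gamma$. Fix $\varepsilon>0$. Almost every point of $\Gamma$ is the center of arbitrarily small balls $D$ such that $\HH(\Gamma\cap\partial D)=0$ and $\HH(\partial D\setminus W)\le\varepsilon\HH(\Gamma\cap D)$. By the Vitali-Besicovitch theorem, finitely many of these balls $D_l$, with disjoint closures contained in $B$, cover $\Gamma\cap B$ up to a set of measure $\varepsilon$. Define the closed set
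$$L:=\Big(K\cup(U\cap\partial B)\cup\bigcup_l(\partial D_l\setminus W)\Big)\setminus\bigcup_lD_l.$$
Give the index $k$ to the points of $U\cap B$ and of the $D_l$, and the index $i$ to the other points of $E_i$. This index is locally constant on $B(0,2)\setminus L$, and it is unchanged outside $\bar B$. Each $E_i$ lies in a single component of $\Omega\setminus K$, so $L$ is a competitor in a ball slightly larger than $B$. Thus
$$\HH(\Gamma\cap B)-\varepsilon\le M\,\HH(U\cap\partial B)+M\varepsilon\,\HH(\Gamma\cap B).$$
Let $\varepsilon\to0$. Averaging over the radius gives \eqref{merge2}. \qed

\subsection{Control of the width}

\begin{lem}\label{contact}
Let $B$ be a ball of radius $\rho$ with $\overline{2B}\subset B(0,2)$ and $|E_i\cap B|=\frac12|B|$. Then $\HH(\Gamma_{ik}\cap B)\ge C^{-1}\rho^{N-1}$ for some $k\ne i$.
\end{lem}

{\bf Proof :} By \eqref{area} and the relative isoperimetric inequality, $\sum_j|E_j\cap2B|^{(N-1)/N}\le C\rho^{N-1}$. Let $I$ contain all the indices except those of the $n$ largest sets $E_j\cap2B$. Then $\sum_{j\in I}|E_j\cap2B|\le C\rho^Nn^{-1/(N-1)}$. For $n$ large we have $i\notin I$, and \eqref{merge2} gives
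$$\sum_{j\in I}\HH(\Gamma_{ij}\cap B)\le C\rho^{N-1}n^{-1/(N-1)}.$$
On the other hand, $P(E_i;B)\ge C^{-1}\rho^{N-1}$. For a large fixed $n$, at least half of this perimeter is shared with the $n$ largest sets. \qed

\medskip
Set $v_i(t):=|E_i\cap B(0,t)|$ and $h:=1/240$.

\begin{lem}\label{width}
If $1\le t\le\frac32-2h$ and $v_i(t+2h)<\frac12|B(0,h)|$, then
$$v_i(t)\le C\,v_i(t+2h)^{\frac1{N-1}}\,P(E_i;B(0,t+h)).$$
\end{lem}

{\bf Proof :} Each point of $E_i\cap B(0,t)$ is the center of a ball of radius $\rho\le h$ in which $E_i$ has half of the volume. Lemma \ref{contact}, followed by \eqref{merge2} in $B(0,t+h)$ with $I=\{i\}$, gives $\rho^{N-1}\le Cv_i(t+2h)$. Select disjoint balls of this kind, with radii $\rho_l$, whose fivefold enlargements cover $E_i\cap B(0,t)$. Then $v_i(t)\le C\sum\rho_l^N$, while $\sum\rho_l^{N-1}\le CP(E_i;B(0,t+h))$ by the relative isoperimetric inequality. \qed

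\subsection{The decay estimate}

Let $T_n(t)$ be the sum of the numbers $v_i(t)$, the $n$ largest being omitted.

\begin{prop}\label{decay}
Let $N\le4$, $\alpha\ge0$ and $1\le t\le\frac32-2h$. If $T_n(t+2h)\le An^{-\alpha}$ for all $n\ge1$, then $T_n(t)\le A'n^{-\alpha-1/7}$ for all $n\ge1$, where $A'$ depends only on $A$, $\alpha$ and $M$.
\end{prop}

{\bf Proof :} Number the components so that $v_i(t+2h)$ is nonincreasing in $i$. Let $n$ be large and $1\le k\le n$. For $i>2n$ we have $v_i(t+2h)\le T_n(t+2h)/n\le An^{-1-\alpha}$. By Lemma \ref{width},
$$T_{2n}(t)\le\sum_{i>2n}v_i(t)\le C(An^{-1-\alpha})^{\frac1{N-1}}\sum_{i>2n}P(E_i;B(0,t+h)).$$

The last sum involves the interfaces $\Gamma_{ij}$ with $i>2n$. For those with $j>k$, we apply \eqref{merge2} once, with $I=\{l\,;\ l>k\}$. For each $j\le k$, we apply \eqref{merge2} to merge $I=\{l\,;\ l>2n\}$ with $E_j$. This gives
$$\sum_{i>2n}P(E_i;B(0,t+h))\le C\big(T_k(t+2h)+k\,T_{2n}(t+2h)\big)\le CA(k^{-\alpha}+kn^{-\alpha}).$$
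Take $k=\lceil n^{\alpha/(1+\alpha)}\rceil$. Then $T_{2n}(t)$ is bounded by a multiple of $n^{-\alpha'}$, where
$$\alpha'=\frac{1+\alpha}{N-1}+\frac{\alpha^2}{1+\alpha}=\alpha+\frac{1+\alpha}{N-1}+\frac1{1+\alpha}-1\ge\alpha+\frac2{\sqrt{N-1}}-1.$$
For $N\le4$ this exceeds $\alpha+1/7$. We conclude because $T_n(t)$ is bounded and nonincreasing in $n$. \qed

\medskip
{\bf Proof of Theorem \ref{low} :} We start from $T_n(3/2)\le|B(0,2)|$ and apply Proposition \ref{decay} thirty times. This gives $T_n(5/4)\le Cn^{-30/7}$.

We finish with the elimination argument of \cite{ct}. Let $U$ be the union of all the $E_i$ except the $n$ largest in $B(0,5/4)$, and let $V(t):=|U\cap B(0,t)|$. We use Lemma \ref{merge} to merge $U$ with each of these $n$ components in turn. It follows that the perimeter of $U\cap B(0,t)$ is at most $(nM+1)V'(t)$ for almost every $t$. Hence $V^{1-1/N}\le CnV'$. If $V(1)>0$, we deduce that $T_n(5/4)=V(5/4)\ge(Cn)^{-N}$. Since $30/7>N$, this is false for some $n$ depending only on $M$. For this $n$, the open set $U$ does not meet $B(0,1)$. \qed

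\section{Construction of a counterexample}

Let $N\ge5$. We first build a family of paths in an infinite graph, and then turn these paths into tubes in $\R^N$. Constants depend only on $N$.

\subsection{Cells and labels}

The digit of $n\in\Z$ at position $i\ge0$ is $\lfloor n/8^i\rfloor$ mod $8$. A point $p\in\Z^4$ is \emph{admissible} if there is no position at which its four coordinates all have the digit $5$.

A \emph{block of order $r$} is a set $\{p\in\Z^4\,;\ \lfloor p/8^r\rfloor=q\}$, with integer parts taken coordinatewise. It is called admissible if $q$ is. A block that contains an admissible point is admissible. An admissible block of order $r+e$ contains exactly
\begin{equation}\label{theta}
(8^4-1)^e=\theta^e8^{4e},\qquad\theta:=1-8^{-4},
\end{equation}
admissible blocks of order $r$.

A \emph{cell} is a pair $v=(m,p)$ with $m\in\Z$ and $p$ admissible. Its level is $m$, its weight is $a(v):=8^{(N-1)m}$, and its parent is $(m+1,\lfloor p/8\rfloor)$. Two cells are \emph{adjacent} if one is the parent of the other, or if they have the same level and their points differ by a unit coordinate vector.

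The \emph{rank} of an integer is the first position at which its digit is at least $4$, or $+\infty$ if there is none. For $j\ge0$, let $Z_j$ be the set of points having at least three coordinates with rank in $\{j,j+1,j+2\}$. Two triples of coordinates always overlap, so
\begin{equation}\label{window}
Z_j\cap Z_{j'}\ne\emptyset\quad\Longrightarrow\quad|j-j'|\le2.
\end{equation}
Let $k(p)$ be the smallest $j$ such that $p\in Z_j$, and set $k(p)=0$ if there is none.

A \emph{label} is a pair of integers $(k,t)$ with $k\ge0$ and $0\le t<8^k$. The \emph{background label} of $v=(m,p)$ is
$$\beta(v):=\big(k(p),\ p_1+p_2+p_3+p_4\ \mathrm{mod}\ 8^{k(p)}\big).$$

\subsection{The paths}

Let $(m,p)$ be a cell with background label $\ell=(k,t)$. We define an infinite path of adjacent cells that starts at $(m,p)$, and we say that it carries the label $\ell$.

Write $t=\sum t_i4^i$ in base $4$, and set
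$$z_i:=(t_{3i},\ t_{3i+1},\ t_{3i+2},\ t_{3i}+t_{3i+1}+t_{3i+2}\ \mathrm{mod}\ 4)\in\{0,1,2,3\}^4.$$
Any three of the four coordinates of $z_0,\dots,z_{j-1}$ determine $t$ modulo $64^j$.

Let $\kappa:=\lfloor k/2\rfloor$ and $j_n:=\min(n,\kappa)$. Set $\pi_0:=p$. For $n\ge1$, we obtain $\pi_n$ from $\lfloor p/8^n\rfloor$ by replacing the four digits at each position $i<j_n$ by $z_i$, and the four digits at position $j_n$ by $(4,4,4,4)$. All the $\pi_n$ are admissible.

\emph{Stage $n$} of the path runs at level $m+n$, from $\pi_n$ to $8\pi_{n+1}$. It consists of four segments, each moving one coordinate to its final value. The path then steps to the parent $(m+n+1,\pi_{n+1})$, where the next stage begins.

The order of the four moves is chosen so as to meet only admissible points. Above position $j_{n+1}+1$ no digit changes during the stage. At the positions up to $j_{n+1}+1$, the point $8\pi_{n+1}$ has no digit $5$, and $\pi_n$ has a digit $5$ at no more than three of them. For each of these three positions, select a coordinate of $\pi_n$ whose digit there is not $5$. We first move a coordinate that was not selected. During this move, the selected coordinates keep the point admissible. During the other moves, the coordinate that was moved first does so. We fix a rule for this choice that depends only on $\pi_n$ and $j_{n+1}$.

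The following properties come directly from the definition.

\begin{itemize}
\item[(P1)] Stage $n$ stays in the block of order $j_n+3$ that contains $\lfloor p/8^n\rfloor$.
\item[(P2)] If $n\ge1$, stage $n$ lies in $Z_{j_n}$. Indeed, the coordinates of $\pi_n$ have rank $j_n$, and those of $8\pi_{n+1}$ have rank $j_n+1$ or $j_n+2$.
\item[(P3)] If $n\ge1$, a point of stage $n$ determines $t$ modulo $64^{j_n}$, once we know $j_n$, which coordinate is moving, and which ones have already moved.
\item[(P4)] Given the label, the level and $n$, stage $n$ is determined by the block of order $j_n$ that contains $\lfloor p/8^n\rfloor$. If $n\ge\max(\kappa,1)$, the value of $n$ is not needed.
\end{itemize}

Let $T_\ell$ be the set of cells that lie on a path carrying $\ell$. Note that $v\in T_{\beta(v)}$. For each $v\in T_\ell$, choose one such path through $v$, and let $\gamma_{\ell,v}$ be its portion from $v$ onwards.

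\subsection{Two counting estimates}

\begin{lem}\label{congestion}
Each cell belongs to at most $C_1$ of the sets $T_\ell$.
\end{lem}

{\bf Proof :} Fix a cell $(m',p')$. Suppose that it lies on stage $n$ of a path that starts at $(m'-n,p)$ and carries $(k,t)$. If $n=0$, then (P1) leaves boundedly many choices for $p$, hence for the label.

Now let $n\ge1$. By (P2) and \eqref{window}, there are at most three possible values of $j:=j_n$. By (P3), there are then boundedly many possible values of $t$ modulo $64^j$.

If $n\ge\kappa$, then $k\in\{2j,2j+1\}$, and there are boundedly many labels.

If $n<\kappa$, then $n=j$ and $k\ge2j+2$. By (P1), $p$ lies in a block $R$ of order $2j+3$ determined by $p'$. If $k\ge2j+3$, some coordinate of $p$ has rank in $\{k,k+1,k+2\}$. A rank at least $2j+3$ can be read from the digits that define $R$, so $k$ takes at most $13$ values in all. Finally, $p_1+\dots+p_4$ lies in a known interval of length $4\cdot8^{2j+3}$, and it is congruent to $t$ modulo $64^j$. So this sum takes boundedly many values, and so does $t$. \qed

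\medskip
The next lemma is the only place, besides the finiteness of the area, where $N\ge5$ is needed.

\begin{lem}\label{load}
For all labels $\ell$ and $s$, possibly equal, and every cell $v'$,
$$\sum\big\{a(v)\,;\ v\in T_\ell,\ \beta(v)=s,\ v'\in\gamma_{\ell,v}\big\}\le Ca(v').$$
\end{lem}

{\bf Proof :} Write $\ell=(k,t)$, $s=(k_s,t_s)$ and $v'=(m',p')$. Let $v$ be a cell in the sum. On the chosen path, with starting point $p$, let $v$ belong to stage $n$ and $v'$ to stage $n'\ge n$. Since $N\ge5$,
\begin{equation}\label{ratio}
a(v)\le8^{-4(n'-n)}a(v').
\end{equation}
If $n\ge1$, then (P2) and \eqref{window} give
\begin{equation}\label{ks}
j_n-2\le k_s\le j_n.
\end{equation}
Along each of the four segments of a stage, the sum of the coordinates is strictly monotone, and the length is at most $8^{j_n+3}$. By \eqref{ks}, a stage contains at most $C$ cells with background label $s$. This also holds for $n=0$, where the length is bounded. So it is enough to count stages.

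\emph{Stages with $n\ge\kappa$.} Fix $e:=n'-n$. By (P1), $\lfloor p/8^n\rfloor$ lies in a block of order $\kappa+3+e$ determined by $p'$. By (P4) and \eqref{theta}, at most $C\theta^e8^{4e}$ stages occur at level $m'-e$. By \eqref{ratio}, their total contribution is at most $C\sum_e\theta^ea(v')$.

\emph{Stages with $n<\kappa$.} Here $k\ge2$, so $p\in Z_k$. We claim that if $r\le k$ and $r\le r'\le k+3$, then a block of order $r'$ contains at most
\begin{equation}\label{slice}
C\,64^{r'-r}
\end{equation}
blocks of order $r$ that contain the starting point of a path carrying $\ell$. Indeed, three coordinates of such a point have all their digits less than $4$ at the positions below $k$. This leaves at most $C4^{3(r'-r)}$ choices for their digits at the positions $r,\dots,r'-1$. The fourth coordinate is then known modulo $8^k$ up to an error $3\cdot8^r$, and it lies in a given interval of length at most $8^{k+3}$. The claim follows.

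By \eqref{ks}, $n$ takes at most four values. Fix $n$ and $n'$. By (P1), $p$ lies in a block of order $n'+j_{n'}+3$ determined by $p'$. By (P4), stage $n$ is determined by the block of order $2n$ that contains $p$.

If $n'\le\kappa$, then \eqref{slice} with $r=2n$ and $r'=2n'+3$ gives at most $C8^{4(n'-n)}$ stages. By \eqref{ratio}, they contribute at most $Ca(v')$. Only four such values of $n'$ can occur, since either $n'=0$ or $p'\in Z_{n'}$.

If $n'>\kappa$, we first use \eqref{theta} to split our block into admissible blocks of order $2\kappa+3$, and we apply \eqref{slice} in each of them. This gives at most $C\theta^{n'-\kappa}8^{4(n'-n)}$ stages, which contribute at most $C\theta^{n'-\kappa}a(v')$. The sum over $n'$ converges. \qed

\subsection{The set $K$}

To a cell $v=(m,p)$ we associate the box
$$Q_v:=8^m(p+[0,1]^4)\times[-8^m,8^m]^{N-4}.$$
Let $X_v$ be the interior of $Q_v$ minus the boxes of its $8^4-1$ children. The $X_v$ are disjoint, and they are all similar to one connected Lipschitz domain. (For $N=5$, the upper and lower halves are joined by the column left free by the digits $(5,5,5,5)$.)

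Let $S$ be the set of points that lie in some $Q_v$ at every level. It is closed and contains the origin. The sets $\bar X_v$ cover $\R^N\setminus S$ and are locally finite there. By \eqref{theta} and $N\ge5$, the weights of the descendants of a cell have a finite sum. In particular $\HH(S)=0$.

If $v$ and $v'$ are adjacent, then $\partial X_v\cap\partial X_{v'}$ contains a flat piece of dimension $N-1$. In it we fix $C_1$ small open discs with disjoint closures, in a way that depends only on the relative position of the two cells. By Lemma \ref{congestion}, we can assign a different disc to each label $\ell$ such that both $v$ and $v'$ belong to $T_\ell$.

We now cut $X_v$ into \emph{pieces}. For each $\ell\ne\beta(v)$ with $v\in T_\ell$, join the discs of $\partial X_v$ assigned to $\ell$ by a tree inside $X_v$. Since $N\ge3$, these trees can be taken disjoint. Thicken them into connected Lipschitz \emph{tubes} $X_{v,\ell}$ with disjoint closures, each meeting $\partial X_v$ exactly along its own discs. We take the tubes thin enough for the rest of $X_v$ to be a connected Lipschitz domain. This rest is the \emph{background} $X_{v,\beta(v)}$. There are only finitely many patterns of discs, so we can arrange that there are finitely many pieces up to similarity.

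The piece $X_{v,\ell}$ is given the label $\ell$. Across a disc assigned to $\ell$, both sides have the label $\ell$. Therefore two pieces with different labels that share a boundary of positive area are of one of two kinds:
\begin{equation}\label{kinds}
\text{two backgrounds, or a tube and the background of the same cell.}
\end{equation}

Let $E_\ell$ be the open set of points near which the label equals $\ell$ almost everywhere, and set
$$K:=\R^N\setminus\bigcup_\ell E_\ell.$$
The set $K$ is closed, and it is contained in the union of $S$ and the boundaries of the pieces. So it has locally finite measure. Almost every point of $K$ lies between two pieces with different labels. Every ball centered on $K$ contains two labels on sets of positive volume, so it meets $K$ in a set of positive $\HH$ measure.

For every cell $v=(m,p)$ and every $k\ge0$, the descendant
$$\big(m-k-3,\ 8^{k+3}p+8^{k+2}(4,4,4,4)\big)$$
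has a background label of the form $(k,t)$. Each ball centered on $S$ contains some $Q_v$. Hence it meets infinitely many of the sets $E_\ell$, and so infinitely many components of $\R^N\setminus K$. In particular $S\subset K$.

\subsection{Conclusion about quasiminimality}

Below, integrals over the boundary of a piece refer to the trace from inside that piece.

\begin{lem}\label{trace}
Let $\ell$ and $s$ be labels. Let $f\in BV_{loc}(\R^N)$ vanish on $E_\ell$ outside a bounded set. Then
$$\sum_{v\in T_\ell,\ \beta(v)=s}\ \int_{\partial X_{v,\ell}}|f|\,d\HH\le C|Df|(E_\ell).$$
\end{lem}

{\bf Proof :} For $v\in T_\ell$, let $f_v$ be the mean value of $f$ on $X_{v,\ell}$. Let $\mu(v)$ be the $|Df|$ measure of the union of $X_{v,\ell}$ and the discs of $\partial X_v$ assigned to $\ell$. Then $\sum_v\mu(v)\le2|Df|(E_\ell)$.

Since there are finitely many shapes, the trace and Poincar\'e inequalities give
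$$\int_{\partial X_{v,\ell}}|f-f_v|\,d\HH\le C\mu(v).$$
If $v,v'\in T_\ell$ are adjacent, we compare the two traces on their common disc and get $|f_v-f_{v'}|\le C(\mu(v)+\mu(v'))/a(v)$.

A set $X_v$ of level $m$ lies outside $(-8^{m-1},8^{m-1})^N$, because this cube is covered by boxes of level $m-1$. So $f_{v'}=0$ far enough along $\gamma_{\ell,v}$. Summing along this path,
$$\int_{\partial X_{v,\ell}}|f|\,d\HH\le Ca(v)\sum_{v'\in\gamma_{\ell,v}}\frac{\mu(v')}{a(v')}.$$
Now sum over $v$, exchange the two sums, and apply Lemma \ref{load}. \qed

\medskip
{\bf Proof of Theorem \ref{high} :} It remains to check quasiminimality. Let $L$ be a competitor for $K$ in a ball $B$, with $\HH(L\setminus K)<\infty$. By the separation condition, a component of $\R^N\setminus L$ meets at most one of the sets $E_\ell\setminus B$. We give it the corresponding label, or the label $(0,0)$ if it meets none. This defines a locally constant function $\lambda$ on $\R^N\setminus L$.

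The open sets $F_s:=\{\lambda=s\}$ have their boundaries in $L$, so they have locally finite perimeter. They agree with the $E_s$ outside $B$. A point belongs to at most two of their reduced boundaries, hence
\begin{equation}\label{new}
\sum_\ell\sum_sP(F_s;E_\ell)\le2\HH(L\setminus K).
\end{equation}

Let $y\in K\setminus L$ lie between two pieces with different labels. The function $\lambda$ is constant near $y$. Either one of the two pieces is a background whose label differs from $\lambda(y)$, or else, by \eqref{kinds}, one of them is a tube $X_{v,\ell}$ and $\lambda(y)=\beta(v)\ne\ell$. Therefore
$$\HH(K\setminus L)\le\sum_s\sum_{\beta(v)=s}\int_{\partial X_{v,s}}(1-{\bf 1}_{F_s})\,d\HH+\sum_{\ell\ne s}\ \sum_{v\in T_\ell,\ \beta(v)=s}\int_{\partial X_{v,\ell}}{\bf 1}_{F_s}\,d\HH.$$
Outside $B$, the function $1-{\bf 1}_{F_s}$ vanishes on $E_s$, and ${\bf 1}_{F_s}$ vanishes on $E_\ell$ for $\ell\ne s$. So Lemma \ref{trace} bounds the term of index $(\ell,s)$ by $CP(F_s;E_\ell)$, where $\ell=s$ in the first sum. By \eqref{new}, $\HH(K\setminus L)\le2C\,\HH(L\setminus K)$. \qed

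\medskip
{\bf Proof of Corollary \ref{weight} :} Let $\sigma=1$ on $K$ and $\sigma=M$ elsewhere. Replacing $K$ by a competitor $L$ changes the surface energy by $M\HH(L\setminus K)-\HH(K\setminus L)\ge0$. So $(u,K)$ is a global minimizer for every $u$ that is constant on each $E_\ell$.

Let $(q_k)$ be a dense sequence in $[0,1]$. Choose distinct constants in $[0,1]$, the one on $E_{(k,t)}$ being within $2^{-k}$ of $q_k$. For every $k$, each ball centered at the origin meets some $E_{(k,t)}$. Hence every number in $[0,1]$ is a limit value of $u$ at the origin. \qed

\begin{thebibliography}{99}

\bibitem{afp1} L. Ambrosio, N. Fusco and D. Pallara. Partial regularity of free discontinuity sets II. \emph{Ann. Scuola Norm. Sup. Pisa} 24 (1997).

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

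\bibitem{ct} G. Congedo and I. Tamanini. On the existence of solutions to a problem in multidimensional segmentation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8 (1991).

\bibitem{d} G. David. \emph{Singular sets of minimizers for the Mumford-Shah functional}. Progress in Mathematics 233, Birkh\"auser, 2005.

\bibitem{ds} G. David and S. Semmes. Quasiminimal surfaces of codimension 1 and John domains. \emph{Pacific J. Math.} 183 (1998).

\bibitem{dea} F. Deangelis. Solution of the Mumford-Shah conjecture. arXiv:2609.26732.

\bibitem{dg} E. De Giorgi. Free discontinuity problems in calculus of variations. In \emph{Frontiers in pure and applied mathematics}, North-Holland, 1991.

\bibitem{dcl} E. De Giorgi, M. Carriero and A. Leaci. Existence theorem for a minimum problem with free discontinuity set. \emph{Arch. Rational Mech. Anal.} 108 (1989).

\bibitem{dpf} G. De Philippis and A. Figalli. Higher integrability for minimizers of the Mumford-Shah functional. \emph{Arch. Ration. Mech. Anal.} 213 (2014).

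\bibitem{ll} C. Labourie and A. Lemenant. Finite number of traces for Mumford-Shah minimizers in dimension 2. arXiv:2509.24426.

\bibitem{lt} C. Labourie and Y. Teplitskaya. Optimal regularity for quasiminimal sets of codimension one in $\R^2$ and $\R^3$. arXiv:2411.07210.

\bibitem{lm} G. Lawlor and F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166 (1994).

\bibitem{lem} A. Lemenant. Regularity of the singular set for Mumford-Shah minimizers in $\R^3$ near a minimal cone. arXiv:0806.2994.

\bibitem{mt} U. Massari and I. Tamanini. On the finiteness of optimal partitions. \emph{Ann. Univ. Ferrara} 39 (1993).

\bibitem{ms} D. Mumford and J. Shah. Optimal approximations by piecewise smooth functions and associated variational problems. \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{oai} OpenAI. Interior regularity of planar Mumford-Shah minimizers. Preprint, 2026.

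\end{thebibliography}

\end{document}
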